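# The homotopy type of the boundary of Outer space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the boundary of the bordification $\mathcal J_n$ of Outer space is homotopy equivalent to a wedge of $(n-2)$-spheres, answering a question of Vogtmann. It is equivalent to the poset of free quotients of $F_n$, which we show is Cohen–Macaulay. We also prove that the simplicial boundary of unreduced Outer space, equivalently the complex of free factor systems, is homotopy equivalent to a wedge of $(2n-3)$-spheres. Both results are extended to any number of marked points.

## 1. Introduction

Fix $n\ge 2$ and put $F=F_n$. Let $M_{n,s}$ be $\#_n(S^1\times S^2)$ with $s$ open balls removed, and let $\mathbb S_{n,s}$ be its sphere complex. A sphere system is *incomplete* if some complementary component is not simply connected. We study two subcomplexes
$$\partial^r_{n,s}\subset \partial_{n,s}\subset \mathbb S_{n,s}.$$
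Here $\partial_{n,s}$ consists of the incomplete systems, and $\partial^r_{n,s}$ of the incomplete systems with no separating sphere. For $s=0$ they are the simplicial boundaries of unreduced and reduced Outer space.

Let $\mathcal J_{n,s}$ be jewel space [BSV, V]. The space $\mathcal J_n=\mathcal J_{n,0}$ is homeomorphic to the Bestvina–Feighn bordification [BF].

### Previous results

* Vogtmann [V] proved that $\partial\mathcal J_{n,s}\simeq\partial^r_{n,s}$, which she denotes $\mathscr S_\infty(M_{n,s})$, and that $\partial\mathcal J_n$ is $(n-3)$-connected. She asked whether $\partial \mathcal J_n$ is a wedge of $(n-2)$-spheres. She asked the same for $\partial\mathcal J_{n,s}$, with spheres of dimension $n-3+s$.
* Brück and Gupta [BG, Theorem B] proved that $\partial_{n,0}$ is $(n-2)$-connected. They also showed it is equivalent to the Handel–Mosher complex $\mathcal{FF}_n$ of free factor systems, which has dimension $2n-3$ [HM, Proposition 6.1]. They asked for the homotopy types of $\partial_{n,0}$ and $\partial^r_{n,0}$.
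* Sphericity results in dimension $2n-3$ are known for two related complexes: non-simple disc systems in a handlebody (Petersen–Wade [PW]), and the common basis complex of $F$ (Brück–Miller–Piterman [BMP]).
* In August 2026 Brück [Br] showed that the inclusion of $\partial_{n,0}$ into a certain thickening is $(2n-3)$-connected. He gave this as evidence that $\partial_{n,0}$ is $(2n-3)$-spherical, an $\mathrm{Out}(F_n)$-analogue of Rognes's connectivity conjecture, and left that problem open.

### New results

Let $\mathcal Q_n=\mathcal Q(F)$ be the poset, under inclusion, of normal subgroups $1\ne N\ne F$ such that $F/N$ is free. Finitely generated free groups are Hopfian, so the rank of $F/N$ strictly decreases along chains. Thus $\dim \mathcal Q_n=n-2$.

**Theorem A.** *Let $n\ge2$ and $s\ge0$. Sending a sphere system to the kernel of the map from $F$ to the fundamental group of its dual graph gives a homotopy equivalence $\partial^r_{n,s}\to\mathcal Q_n$. The poset $\mathcal Q_n$ is homotopy Cohen–Macaulay, and*
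$$\partial\mathcal J_{n,s}\simeq\mathcal Q_n\simeq\bigvee_{\aleph_0}S^{n-2}.$$

This answers Vogtmann's question for $\mathcal J_n$ affirmatively. For $s\geq 2$ the boundary is again spherical, but in dimension $n-2$ rather than $n-3+s$.

**Theorem B.** *For $n\ge 2$,*
$$\partial_{n,0}\simeq\mathcal{FF}_n\simeq\bigvee_{\aleph_0}S^{2n-3},\qquad\text{and}\qquad \partial_{n,s}\simeq\bigvee_{\aleph_0}S^{2n-4+s}\quad\text{for } s\ge1 .$$

Vogtmann also asked how $\tilde H_{n-2}(\partial^r_{n,0})$ is related to the dualizing module of $\mathrm{Out}(F)$. Section 6 gives a partial answer: they are not isomorphic when $n$ is odd.

## 2. Splittings and free factor systems

### 2.1. Posets

We identify a poset with its order complex, and a simplicial complex with its face poset. We use three standard facts.

**(P1)** A poset map $r:P\to P$ with $r(x)\le x$ for all $x$, or with $r(x)\geq x$ for all $x$, is homotopic to the identity [Q, 1.3].

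**(P2)** Let $p:P\to Q$ be a poset map. If all fibres $p^{-1}(Q_{\le q})$ are contractible, then $p$ is a homotopy equivalence. If they are all $k$-connected, then $P$ is $k$-connected if and only if $Q$ is [Q, 1.6 and 7.6]. The same holds with $Q_{\geq q}$, and for order-reversing maps.

**(P3)** Let $P^{\rm top}$ be the set $P$ with the downward closed subsets as its open sets. The map $\mu:|P|\to P^{\rm top}$ sending the open simplex $x_0<\dots<x_m$ to $x_0$ is a weak homotopy equivalence [M].

### 2.2. Splittings

Let $G$ be a finitely generated free group. A *splitting* of $G$ is a simplicial $G$-tree $T$, possibly a point, with trivial edge stabilizers and finite quotient. Let $\mathcal V(T)$ be the set of nontrivial elements that fix a point of $T$.

A *free factor system* is a set of the form $\mathcal V(T)$. Equivalently, it is the set of nontrivial elements conjugate into one of $A_1,\dots,A_j$, for a decomposition $G=A_1*\dots*A_j*B$ with $j\geq0$ and $A_i\neq 1$. A finitely generated group of elliptic elements has a fixed point. So this set determines the conjugacy classes of the *factors* $A_i$, and inclusion is the usual order on free factor systems.

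Write $\widehat{\mathcal F}(G)$ for the poset of free factor systems. Then $\mathcal{FF}_n$ is $\widehat{\mathcal F}(F)$ without its least element $\emptyset$ and its greatest element $F\setminus 1$.

Assume $2\operatorname{rk}G+s\ge3$. An *$s$-pointed splitting* is a splitting with chosen vertices $v_1,\dots,v_s$, not necessarily distinct. Their images in $T/G$ are the *marks*. It is *stable* if, at each vertex of $T/G$ with trivial group, the valence plus the number of marks is at least $3$. Let $\mathcal P_s(G)$ be the poset of isomorphism classes of stable $s$-pointed splittings, where $S\ge T$ if $T$ is obtained from $S$ by collapsing orbits of edges.

We recall four standard facts.

**(S1)** Stable pointed splittings, and minimal splittings of $F$ with bivalent vertices allowed, have no nontrivial equivariant automorphisms.

Indeed, the fixed set or axis of such an automorphism is invariant. There is no axis, because either $v_1$ is fixed, or the group has rank at least $2$ and cannot act on a line with trivial edge stabilizers. By stability or minimality, the fixed set is the whole tree.

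**(S2)** For $T\in\mathcal P_0(F)$,
$$\mathcal P_0(F)_{\ge T}\cong\prod_{v}\mathcal P_{d(v)}(G_v).$$
Here $v$ runs over the vertices of $T/F$, with group $G_v$ and valence $d(v)$. A refinement of $T$ blows up each vertex to a $G_v$-tree and specifies an attaching vertex for one representative of each orbit of incident edges.

**(S3)** Taking dual trees identifies the poset of sphere systems in $M_{m,s}$, including the empty system, with $\mathcal P_s(F_m)$. The dual graph is $T/F_m$. The system is incomplete if and only if $\mathcal V(T)\neq\emptyset$, and separating spheres correspond to separating edges.

See [H, AS] for $s=0$. The general case follows from (S2) by gluing a copy of $M_{1,1}$ to each boundary sphere and taking the link of the gluing spheres.

**(S4)** Put $L_s(G,\mathcal A)=\{T\in\mathcal P_s(G):\mathcal V(T)=\mathcal A\}$. If $\operatorname{rk}G\ge2$ and $\mathcal A\ne G\setminus1$, then $L_0(G,\mathcal A)$ is contractible. It is the spine of Outer space relative to $\mathcal A$ ([CV, GL]; see also [BG, §3.2]).

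### 2.3. Forgetting a point

Let $G\ne1$. Call an element of $\mathcal P_{s+1}(G)$ *special* if the mark $s+1$ lies at a vertex of the quotient that has valence one, trivial group and exactly one other mark. Equivalently, the sphere system contains a *special sphere*: one that cobounds a three-holed $3$-sphere with boundary component $s+1$ and one other boundary component. A system contains at most one special sphere.

The non-special elements of $\mathcal P_{s+1}(G)$ correspond bijectively to pairs $(T,c)$, where $T\in\mathcal P_s(G)$ and $c$ is a vertex or an edge of $T$. If $c$ is a vertex, put $v_{s+1}=c$. If $c$ is an edge, subdivide its orbit and let $v_{s+1}$ be the midpoint of $c$. This is injective by (S1). It is surjective because, in a non-special element, forgetting the last mark can destroy stability only by leaving an unmarked bivalent vertex.

In these terms, $(S,c)\ge(T,c')$ if and only if $S\ge T$ and $c'$ lies in the closure of the image $\bar c$ of $c$ in $T$. Put $\pi(T,c)=T$. The map $\pi$ preserves $\mathcal V$.

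**Lemma 2.1.** *For every subposet $P\subset\mathcal P_s(G)$, the map $\pi:\pi^{-1}(P)\to P$ is a homotopy equivalence.*

*Proof.* Let $T\in P$. By (P1), the map $(S,c)\mapsto(T,\bar c)$ deforms $\pi^{-1}(P_{\ge T})$ onto $\pi^{-1}(T)$. This is the face poset of the tree $T$, so it is contractible. Apply (P2). ∎

**Lemma 2.2.** *$L_s(G,\mathcal A)$ is contractible for every $\mathcal A\in\widehat{\mathcal F}(G)$.*

*Proof.* If $\mathcal A=G\setminus 1$, which includes the case $G=1$, the one-point tree is a least element.

Otherwise use induction on $s$. In rank at least $2$, the case $s=0$ is (S4). In rank $1$ the first case is $L_1(\mathbb Z,\emptyset)$, which is a point. For the inductive step, deleting the special sphere, if present, deforms $L_{s+1}(G,\mathcal A)$ onto $\pi^{-1}(L_s(G,\mathcal A))$. Apply Lemma 2.1. ∎

For $Y=\mathcal{FF}_n$, the next statement is due to Brück and Gupta [BG].

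**Proposition 2.3.** *Let $Y\subset\widehat{\mathcal F}(F)$ be any subposet, with preimage $\mathcal V^{-1}(Y)\subset\mathcal P_0(F)$. The order-reversing map $\mathcal V:\mathcal V^{-1}(Y)\to Y$ is a homotopy equivalence.*

*Proof.* By (P2), it suffices to show that $Z=\mathcal V^{-1}(Y_{\ge\mathcal A})$ is contractible for each $\mathcal A\in Y$. Consider the inclusion $L_0(F,\mathcal A)\to Z$. Its fibre over $Z_{\geq T}$ is $\{S\ge T:\mathcal V(S)=\mathcal A\}$.

For each vertex group $G_v$ of $T$, the set $\mathcal A\cap G_v$ is a free factor system of $G_v$. To see this, restrict a splitting that realizes $\mathcal A$ to a minimal $G_v$-subtree.

For $S\geq T$, both $\mathcal V(S)$ and $\mathcal A$ are conjugation-invariant subsets of $\mathcal V(T)$. So they agree if and only if their intersections with every $G_v$ agree. By (S2), the fibre is therefore
$$\prod_v L_{d(v)}(G_v,\mathcal A\cap G_v),$$
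which is contractible by Lemma 2.2. Hence $Z\simeq L_0(F,\mathcal A)$, which is contractible. ∎

## 3. Free factor systems inside a kernel

For a normal subgroup $N$ of $F$, put
$$Y_N=\{\mathcal A\in\widehat{\mathcal F}(F):\emptyset\ne\mathcal A\subset N\}.$$

**Theorem 3.1.** *For every $N\in\mathcal Q_n$, the poset $Y_N$ is contractible.*

The idea is to map splittings to a tree for $F/N$, and to select the elements of $N$ whose axes have the smallest images.

Let $X$ be the Cayley tree of $F/N$ for some basis, with edges of length one. The group $F$ acts on $X$, and every point has stabilizer exactly $N$. Put
$$U=\mathcal V^{-1}(Y_N\cup\{\emptyset\}),\qquad U_\infty=\mathcal V^{-1}(Y_N).$$
By Proposition 2.3, $U$ is contractible and $\mathcal V:U_\infty\to Y_N$ is a homotopy equivalence.

For $T\in U$, let $\operatorname{Map}(T)$ be the space of equivariant maps from the vertex set of $T$ to $X$, with the supremum metric. The vertex stabilizers of $T$ lie in $N$, so $\operatorname{Map}(T)$ is a finite product of copies of $X$. In particular it is contractible. We extend each $f\in \operatorname{Map}(T)$ linearly over edges.

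For $g\ne1$, let $C_T(g)$ be the axis of $g$, or its unique fixed point. For $g\in N\setminus1$, define
$$D_f(g)=\operatorname{diam}f(C_T(g)).$$
Since $g$ acts trivially on $X$, the set $f(C_T(g))$ is the convex hull of finitely many images of vertices. Hence
$$|D_f(g)-D_{f'}(g)|\le2\,d(f,f').\tag{1}$$

The images of the vertices of $T$ form finitely many orbits under the proper action of $F/N$ on $X$. So $D_f$ takes only finitely many values in any bounded interval. Let $\delta(f)$ be its minimum, and put
$$\mathcal A(f)=\{g\in N\setminus1: D_f(g)=\delta(f)\}.$$
This set is nonempty. Elliptic elements have $D_f=0$, so
$$\mathcal V(T)\subset\mathcal A(f).\tag{2}$$
There is $\eta>0$ such that $D_f\ge\delta(f)+\eta$ outside $\mathcal A(f)$. By (1),
$$\mathcal A(f')\subset\mathcal A(f)\quad\text{whenever }d(f,f')<\eta/4.\tag{3}$$

**Lemma 3.2.** *$\mathcal A(f)$ is a free factor system. Hence $\mathcal A(f)\in Y_N$.*

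The tree in the proof is a variant of the trees in Skora's folding construction (see [GL, §3]), taken at the first moment when some nontrivial element is elliptic.

*Proof.* Put $r=\delta(f)/2$. For each vertex or closed edge $c$ of $T$, let $Z_c$ be the closed $r$-neighbourhood of $f(c)$ in $X$. These are compact subtrees, and they fall into finitely many orbits. Subdivide $X$ equivariantly so that they are all subcomplexes. Define
$$T'=\Big(\bigsqcup_c\{c\}\times Z_c\Big)\Big/\sim,$$
where $(v,x)\sim(e,x)$ whenever $v$ is an endpoint of $e$ and $x\in Z_v$.

The group $F$ acts on the graph $T'$ with finite quotient. The projection $T'\to X$ is equivariant and is injective on each piece $\{c\}\times Z_c$.

The graph $T'$ is a tree. Indeed, build $T$ from a vertex by adding one edge at a time. Each step attaches a tree $Z_e$ to the part of $T'$ already built, along a nonempty subtree $Z_v$.

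For $x\in X$, let $P_x\subset T$ be the preimage under $f$ of the closed ball $B(x,r)$. It meets a closed cell $c$ exactly when $x\in Z_c$, and the intersection is then connected. So the points of $T'$ over $x$ correspond $N$-equivariantly to the components of $P_x$.

Thus $g\neq1$ fixes a point of $T'$ over $x$ if and only if $g\in N$ and $g$ preserves a component of $P_x$. Every nonempty closed $g$-invariant subtree of $T$ contains $C_T(g)$. So the condition is equivalent to
$$g\in N\quad\text{and}\quad f(C_T(g))\subset B(x,r).\tag{4}$$

For $g\in N\setminus1$, the compact tree $f(C_T(g))$ has diameter at least $2r$. It lies in a ball of radius $r$ if and only if its diameter equals $2r$. In that case the centre is unique, being the midpoint of any diameter.

Hence the nontrivial elliptic elements of $T'$ are exactly the elements of $\mathcal A(f)$. The fixed set of each lies over a single point of $X$, so it contains no edge. Therefore $T'$ is a splitting with $\mathcal V(T')=\mathcal A(f)$. ∎

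*Proof of Theorem 3.1.* If $S\ge T$ in $U$, the collapse $S\to T$ induces an embedding $\operatorname{Map}(T)\subset\operatorname{Map}(S)$. These embeddings are compatible with composition. The collapse sends $C_S(g)$ onto $C_T(g)$, so the embedding changes neither $D_f$ nor $\mathcal A(f)$.

For each closed simplex $\sigma=(T_0<\dots<T_m)$ of $|U|$, choose a continuous map
$$\sigma\to\operatorname{Map}(T_m),\qquad p\mapsto f_p,$$
that extends the maps chosen on its faces. This is possible by induction on dimension, because $\operatorname{Map}(T_m)$ is contractible. By Lemma 3.2 we obtain a well-defined map
$$\alpha:|U|\to Y_N^{\rm top},\qquad\alpha(p)=\mathcal A(f_p).$$
By (3) it is continuous on each closed simplex, so it is continuous. Its existence also shows that $Y_N\ne\emptyset$.

By (P3), the map $\beta=\mu\circ|\mathcal V|:|U_\infty|\to Y_N^{\rm top}$ is a weak equivalence. It sends the open simplex $T_0<\dots<T_m$ to $\mathcal V(T_m)$. So (2) gives $\beta(p)\subset\alpha(p)$ for all $p\in|U_\infty|$.

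Put $H(p,t)=\beta(p)$ for $t<1$, and $H(p,1)=\alpha(p)$. For a downward closed set $O$,
$$H^{-1}(O)=\big(\beta^{-1}(O)\times[0,1)\big)\cup\big((\alpha^{-1}(O)\cap|U_\infty|)\times[0,1]\big),$$
which is open. So $H$ is a homotopy from $\beta$ to the restriction of $\alpha$.

That restriction factors through the contractible space $|U|$. Thus the weak equivalence $\beta$ is null-homotopic. It follows that $Y_N^{\rm top}$ is weakly contractible, and by (P3) that $|Y_N|$ is contractible. ∎

## 4. Proof of Theorem A

**The equivalence.** The subgroup $\langle\mathcal A\rangle$ generated by a free factor system is normal, and $F/\langle\mathcal V(T)\rangle\cong\pi_1(T/F)$ is free. Put
$$\mathcal F^r=\{\mathcal A:1\ne\langle\mathcal A\rangle\ne F\},$$
and consider the maps
$$\partial^r_{n,0}\hookrightarrow\mathcal V^{-1}(\mathcal F^r)\xrightarrow{\ \mathcal V\ }\mathcal F^r\xrightarrow{\ \mathcal A\mapsto\langle\mathcal A\rangle\ }\mathcal Q_n .$$

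The second poset consists of the incomplete systems containing at least one nonseparating sphere. Deleting all separating spheres shows, by (P1), that the first map is a homotopy equivalence. The second map is an equivalence by Proposition 2.3. The fibre of the third over $(\mathcal Q_n)_{\le N}$ is $Y_N$, so it is an equivalence by Theorem 3.1 and (P2). All three maps are $\mathrm{Out}(F)$-equivariant.

Special spheres separate, and subdividing an edge does not affect whether a graph has a separating edge. Hence $\partial^r_{n,s+1}=\pi^{-1}(\partial^r_{n,s})$. Lemma 2.1 now gives the stated equivalence for all $s$. Vogtmann's theorem gives $\partial\mathcal J_{n,s}\simeq\partial^r_{n,s}$.

**Sphericity.** We recall the connectivity argument of [V]. The complex of all systems of nonseparating spheres in $M_{n,0}$ is contractible: by the argument above it is equivalent to the cone $\mathcal F^r\cup\{\emptyset\}$. A complete system has at least $n$ spheres, so $\partial^r_{n,0}$ contains the $(n-2)$-skeleton of this complex and is $(n-3)$-connected.

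Thus $\mathcal Q_n$ is $(n-3)$-connected and $(n-2)$-dimensional. It is therefore a wedge of $(n-2)$-spheres.

**The number of spheres.** Sending $N$ to its span in $H_1(F;\mathbb Q)$ maps $\mathcal Q_n$ to the Tits building of $\mathbb Q^n$. Given a basis of $F$, the normal closures of its proper nonempty subsets form an $(n-2)$-sphere in $\mathcal Q_n$. This sphere maps isomorphically onto the corresponding apartment.

Every basis of $\mathbb Z^n$ lifts to a basis of $F$, and integral apartments generate the top homology of the building [AR]. So $\tilde H_{n-2}(\mathcal Q_n)$ surjects onto the Steinberg module, which has infinite rank. All our complexes are countable, so the wedge is countably infinite.

**The Cohen–Macaulay property.** Put $\widehat{\mathcal Q}(F)=\mathcal Q(F)\cup\{1,F\}$. Consider an open interval $(N',N)$ in this poset, and let $m=\operatorname{rk}F/N'-\operatorname{rk}F/N$. The interval has dimension at most $m-2$. It suffices to show that it is $(m-3)$-connected.

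Replacing $F$ by $F/N'$, we may assume $N'=1$. The case $N=F$ was treated above, or is vacuous in rank one. So let $N\in\mathcal Q_n$.

By Theorem 3.1 and (P2), the interval is equivalent to $Y^-=\{\mathcal B\in Y_N:\langle\mathcal B\rangle\ne N\}$. Since $Y_N$ is contractible, it suffices by (P2) to show that
$$\Phi=\{\mathcal B\in Y^-:\mathcal B\subset\mathcal A\}$$
is $(m-3)$-connected for every $\mathcal A\in Y_N$. If $\mathcal A\in Y^-$, then $\Phi$ is a cone.

Otherwise the factors $A_1,\dots,A_j$ of $\mathcal A$ have total rank $m$. Systems $\mathcal B\subset\mathcal A$ correspond to tuples $(\mathcal B_i)\in\prod_i\widehat{\mathcal F}(A_i)$. Comparing ranks shows that $\langle\mathcal B\rangle=N$ if and only if $\langle\mathcal B_i\rangle=A_i$ for all $i$. So $(\mathcal B_i)\mapsto(\langle\mathcal B_i\rangle)$ maps $\Phi$ to the poset $\Pi$ obtained from $\prod_i\widehat{\mathcal Q}(A_i)$ by removing its least and greatest elements.

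The fibre below $(N_i)$ is $\prod_i(Y_{N_i}\cup\{\emptyset\})$ without its least element, where $Y_{N_i}$ is formed in $A_i$. This is the join of the $Y_{N_i}$ [Q, 1.9]. Some $N_i$ is nontrivial. The corresponding $Y_{N_i}$ is contractible, by Theorem 3.1 or because it has a greatest element. So the fibre is contractible, and $\Phi\simeq\Pi$.

By Walker's formula for products of bounded posets [Wa],
$$\Pi\cong\Sigma^{j-1}\big(\mathcal Q(A_1)*\dots*\mathcal Q(A_j)\big),$$
where $\mathcal Q(\mathbb Z)=\emptyset=S^{-1}$. This is a wedge of spheres of dimension $\sum_i(\operatorname{rk}A_i-2)+2(j-1)=m-2$. Theorem A follows. ∎

## 5. Proof of Theorem B

The main step is the following vanishing theorem.

**Theorem 5.1.** *$\tilde H_i(\partial_{n,0};\mathbb Z)=0$ for $i\le2n-4$.*

We compute this homology using graphs with red and blue edges. Only graphs that are unions of a red forest and a blue forest will contribute, and these have many vertices.

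The idea is modelled on Willwacher's proof that Kontsevich's graph cohomology vanishes in negative degrees [Wi]. The vertex-splitting homotopy is adapted from Lambrechts–Volić [LV]. Those works concern unmarked graphs in characteristic zero, and we use none of their results.

### 5.1. Coloured marked graphs

A *marked graph* is a finite connected graph with all valences at least $2$, together with an isomorphism of its fundamental group with $F$, up to conjugacy. By (S1), marked graphs have no nontrivial automorphisms.

For a nonempty set $I\subset\{\text{red},\text{blue}\}$, define a chain complex $B(I)$ as follows. In degree $j$ it is generated by the isomorphism classes of marked graphs with $j$ edges, coloured by $I$ and totally ordered. Reordering the edges multiplies a generator by the sign of the permutation. The differential is
$$d(\Gamma;e_1,\dots,e_j)=\sum_{e_i\text{ not a loop}}(-1)^{i-1}(\Gamma/e_i;e_1,\dots,\widehat{e_i},\dots,e_j).$$
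Two edges can be collapsed in succession, in either order, exactly when they form a forest. Hence $d^2=0$.

Let $C$ be the analogous complex of uncoloured marked graphs with no bivalent vertices. It is the simplicial chain complex of the pair $(\mathbb S_{n,0},\partial_{n,0})$, with degrees raised by one. Since $\mathbb S_{n,0}$ is contractible [H],
$$H_j(C)\cong\tilde H_{j-2}(\partial_{n,0}).\tag{5}$$

**Lemma 5.2.** *For $\kappa\in I$, colouring all edges $\kappa$ gives a quasi-isomorphism $C\to B(I)$.*

*Proof.* Filter both complexes by the number of edges of the graph $\Gamma_0$ obtained from $\Gamma$ by erasing bivalent vertices. This filtration is finite.

Orient and order the edges of each $\Gamma_0$. A coloured subdivision of $\Gamma_0$ is then a choice of a nonempty word in $I$ for each edge. So the associated graded complex of $B(I)$ is
$$\bigoplus_{\Gamma_0}W^{\otimes E(\Gamma_0)}.$$
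Here $W$ is spanned by the nonempty words, graded by length. Its differential is the alternating sum of the deletions of one letter, and is zero on words of length one.

Augmenting $W$ by the empty word gives a complex that is contracted by prefixing $\kappa$. So $H_*(W)=\mathbb Z$, generated by the word $\kappa$. The map is therefore a quasi-isomorphism on associated graded complexes. ∎

Write $B=B(\{\text{red},\text{blue}\})$ and $\bar B=B/(B(\text{red})\oplus B(\text{blue}))$. Thus $\bar B$ is spanned by the graphs that use both colours. By Lemma 5.2, the middle term of
$$0\to B(\text{blue})\to B/B(\text{red})\to\bar B\to0$$
is acyclic. With (5), this gives
$$\tilde H_i(\partial_{n,0})\cong H_{i+2}(C)\cong H_{i+3}(\bar B).\tag{6}$$

### 5.2. Mixed vertices

Call a vertex *mixed* if it meets edges of both colours. Call an edge *admissible* if it is not a loop and at least one of its endpoints is not mixed.

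Collapsing an admissible edge preserves the number of mixed vertices, because its unmixed endpoint meets another edge of the same colour. Collapsing any other non-loop edge lowers this number. So the graphs with at most $k$ mixed vertices span a subcomplex $\bar B^{\le k}$, and $\bar B^{\le0}=0$. The differential $d_0$ of $\bar B^{\le k}/\bar B^{\le k-1}$ collapses admissible edges only.

**Lemma 5.3.** *For $1\le k\le n$, the complex $\bar B^{\le k}/\bar B^{\le k-1}$ is acyclic.*

*Proof.* **Step 1: decomposition by type.** Let $\Gamma$ be a generator, with universal cover $\tilde\Gamma$. Its *type* is the following $F$-tree $\tau$ with coloured vertices. The vertices of $\tau$ are the components of the red subgraph and of the blue subgraph of $\tilde\Gamma$. Each mixed vertex of $\tilde\Gamma$ gives an edge joining the two components that contain it.

Thus $\tau$ is a splitting. The edges of $\tau/F$ are the mixed vertices of $\Gamma$. The vertices of $\tau/F$ are the monochromatic components of $\Gamma$, with their fundamental groups as vertex groups.

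A monochromatic component that is a tree has at least two leaves, and its leaves are mixed. So $\tau/F$ has no leaf with trivial group, and $\tau$ is minimal. By (S1), it has no nontrivial automorphisms.

An admissible collapse induces an isomorphism of types. Hence our complex is a direct sum of complexes $B_\tau$, one for each isomorphism class of types. Within $B_\tau$, the mixed vertices and the monochromatic components of all generators are canonically identified, compatibly with admissible collapses.

The graph $\tau/F$ is connected, with $k\le n$ edges and at least two vertices. Its first Betti number is therefore less than $n$, so some vertex group is nontrivial. Fix such a vertex, say a red one.

In every generator of $B_\tau$, this vertex determines a red component $H$ that contains a cycle. Number the mixed vertices of $H$ as $u_1,\dots,u_m$, using the same numbering in all generators. Note that $m\geq1$.

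**Step 2: a chain of subcomplexes.** We define subcomplexes
$$B_\tau=K_0\supset K_1\supset\dots\supset K_m=0,$$
together with a subgraph $H_j\subset H$ for each generator of $K_j$.

Put $H_0=H$. A generator of $K_{j-1}$ belongs to $K_j$ if $u_j$ has valence one in $H_{j-1}$, and the edge $a_j$ of $H_{j-1}$ at $u_j$ ends at some $u_l$ with $l>j$. In that case $H_j$ is $H_{j-1}$ with $u_j$ and $a_j$ removed. The condition cannot hold for $j=m$, so $K_m=0$.

Each $H_j$ is connected and contains a cycle, and its mixed vertices are $u_{j+1},\dots,u_m$. The edges $a_i$ are not admissible, and the remaining edges of $H$ do not meet $u_1,\dots,u_j$. So admissible collapses preserve the defining conditions, and $K_j$ is a subcomplex.

**Step 3: a homotopy.** Let $\Gamma$ be a generator of $K_{j-1}$. Form $\Gamma^+$ by moving all half-edges of $H_{j-1}$ at $u_j$ to a new vertex $u'$, and joining $u_j$ to $u'$ by a new red edge $e_0$. Mark $\Gamma^+$ so that $\Gamma^+/e_0=\Gamma$.

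At least one half-edge is moved, because $H_{j-1}$ is connected and contains a cycle. Thus $u'$ is unmixed and has valence at least $2$. The vertex $u_j$ keeps its blue half-edges and any edges $a_i$ ending there, so it is still mixed. Hence $\Gamma^+$ is a generator of $K_{j-1}$. Define
$$h(\Gamma;e_1,\dots,e_p)=(\Gamma^+;e_0,e_1,\dots,e_p).$$

The admissible edges of $\Gamma^+$ are of three kinds.

1. The edge $e_0$. It contributes $\Gamma$ to $d_0h\Gamma$.
2. The admissible edges $e$ of $\Gamma$. For these, $\Gamma^+/e=(\Gamma/e)^+$. Their contributions cancel $hd_0\Gamma$, because $e_0$ is placed first.
3. The edges $e$ of $H_{j-1}$ that, in $\Gamma$, join $u_j$ to some $u_l$ with $l>j$. In $\Gamma^+/e$, the only edge of $H_{j-1}$ at $u_j$ is $e_0$, and it ends at $u_l$. So $\Gamma^+/e\in K_j$.

Thus $\mathrm{id}-d_0h-hd_0$ maps $K_{j-1}$ into $K_j$. Every cycle in $K_{j-1}$ is therefore homologous to a cycle in $K_j$. Since $K_m=0$, the complex $B_\tau$ is acyclic. ∎

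*Proof of Theorem 5.1.* By Lemma 5.3, $H_*(\bar B)\cong H_*(\bar B/\bar B^{\le n})$. A generator of this quotient has rank $n$ and at least $n+1$ vertices, so it has at least $2n$ edges. Hence $H_j(\bar B)=0$ for $j\le2n-1$. Apply (6). ∎

### 5.3. The homotopy type

**The case $s=0$.** For $n\ge3$, the complex $\partial_{n,0}$ is simply connected by [BG, Theorem B]. By Theorem 5.1 and the Hurewicz theorem, it is $(2n-4)$-connected. For $n=2$, this follows from Theorem 5.1 alone. Since $\partial_{n,0}\simeq\mathcal{FF}_n$ and $\dim\mathcal{FF}_n=2n-3$, both are wedges of $(2n-3)$-spheres.

**The number of spheres.** The complex of graphs on $\{0,\dots,n\}$ that are not $2$-connected is a wedge of $(n-1)!$ spheres of dimension $2n-3$ [BBLSW]. (Compare the fibres over theta graphs in [Br].) Completing each block to a clique deforms this complex, by (P1), onto the poset $\Lambda$ of nonempty, non-complete graphs whose blocks are cliques.

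Let $x_1,\dots,x_n$ be a basis of $F$, and put $x_0=1$. To $\lambda\in\Lambda$ assign the subgroups
$$A_J=\langle x_ix_j^{-1}:i,j\in J\rangle,$$
where $J$ runs over the vertex sets of the blocks with at least one edge.

These are the factors of an element of $\mathcal{FF}_n$. Indeed, spanning trees of the blocks together form a forest. Extend it to a spanning tree on $\{0,\dots,n\}$. The $n$ elements $x_ix_j^{-1}$ along its edges generate $F$, so they form a basis.

The resulting map $\Lambda\to\mathcal{FF}_n$ preserves order. It is injective because the image of $A_J$ in $H_1(F)$ determines $J$. The inclusion of a subcomplex is injective on homology in the top dimension of the ambient complex. Therefore $H_{2n-3}(\mathcal{FF}_n)\ne0$.

Suppose this group of cycles had finite rank. The vertices in the supports of its elements would form a finite nonempty $\mathrm{Out}(F)$-invariant set. This is impossible, since every proper nonzero subspace of $\mathbb Q^n$ has infinite $\mathrm{GL}_n(\mathbb Z)$-orbit. So the wedge is countably infinite.

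**Adding marked points.** Let $R\subset\partial_{n,s+1}$ be the subcomplex of non-special systems. Then $R=\pi^{-1}(\partial_{n,s})$, so $\pi:R\to\partial_{n,s}$ is an equivalence by Lemma 2.1. For $s=0$ there are no special spheres, and hence $\partial_{n,1}\simeq\partial_{n,0}$.

For $s\ge1$, the special spheres are indexed by the pairs $(i,g)\in\{1,\dots,s\}\times F$, through the equation $v_{s+1}=gv_i$. No two of them are adjacent. The link of $(i,g)$ in $\partial_{n,s+1}$ is
$$\{(T,gv_i):T\in\partial_{n,s}\}\subset R.$$
The map $\pi$ sends this link isomorphically onto $\partial_{n,s}$, so its inclusion in $R$ is a homotopy equivalence.

Thus $\partial_{n,s+1}$ is obtained from $R$ by coning off a countably infinite family of such links. The union of $R$ with the first cone is contractible. Collapsing this union gives
$$\partial_{n,s+1}\simeq\bigvee_{\aleph_0}\Sigma\,\partial_{n,s}.$$
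Theorem B follows by induction on $s$. ∎

## 6. Consequences

Let $C^r\subset C$ be spanned by the marked graphs with no separating edge. The coinvariant complex $C\otimes_{\mathrm{Out}(F)}\mathbb Q$ is the rank $n$ commutative graph complex, with orientations given by edge orderings, graded by the number of edges.

**Corollary C.**

1. *There is an exact sequence of $\mathrm{Out}(F)$-modules*
$$0\to C^r_{3n-3}\to\dots\to C^r_{n}\to\tilde H_{n-2}(\partial^r_{n,0})\to0 .$$
2. *For all $k$,*
$$H_k\big(\mathrm{Out}(F);H_{2n-3}(\mathcal{FF}_n;\mathbb Q)\big)\cong H_{2n-1+k}\big(C\otimes_{\mathrm{Out}(F)}\mathbb Q\big).$$
3. *For odd $n\geq3$, the module $\tilde H_{n-2}(\partial^r_{n,0};\mathbb Q)$ is not isomorphic to the dualizing module $H_c^{2n-3}(\mathcal J_n;\mathbb Q)$ over any finite-index subgroup of $\mathrm{Out}(F)$.*

*Proof.* (1) As in (5), $H_j(C^r)\cong\tilde H_{j-2}(\partial^r_{n,0})$. Apply Theorem A.

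(2) Marked graphs have finite stabilizers, so $C\otimes\mathbb Q$ is a bounded complex of projective $\mathbb Q[\mathrm{Out}(F)]$-modules. By Theorem B its only homology is $H_{2n-3}(\mathcal{FF}_n;\mathbb Q)$, in degree $2n-1$. Its coinvariants therefore compute the stated group homology.

(3) It suffices to consider a torsion-free subgroup $\Delta$ of finite index $q$. We compare the Euler characteristics of $H_*(\Delta;-)$ with the two coefficient modules.

For the dualizing module, duality [BF] gives $-\chi(\Delta)$. This is nonzero, because $\chi(\mathrm{Out}(F_n))<0$ for all $n\geq2$ [BV]. For the other module, part (1) gives $-q\epsilon_n$, where
$$\epsilon_n=\sum_\Gamma\frac{(-1)^{v(\Gamma)}}{|\operatorname{Aut}\Gamma|}.$$
The sum is over connected rank $n$ graphs with no separating edge and all valences at least $3$. Here and below, $v(\Gamma)$ counts the vertices of valence at least $3$. We show that $\epsilon_n=0$ for odd $n$.

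We use two standard enumeration formulas [E, Chapter 3]. Let
$$\Omega(y,t)=\sum_\Gamma\frac{(-1)^{v(\Gamma)}\,y^{\#\text{leaves}(\Gamma)}\,t^{\,b_1(\Gamma)}}{|\operatorname{Aut}\Gamma|},$$
summed over connected graphs with at least one edge and no bivalent vertex. By Feynman's formula, $\Omega$ is the asymptotic expansion, as $t\to0^+$, of
$$t\log\left(\frac1{\sqrt{2\pi t}}\int_{\mathbb R}e^{(1+(1+y)x-e^x)/t}\,dx\right)=t\log\frac{e^{1/t}\,t^{(1+y)/t}\,\mathbf\Gamma\big((1+y)/t\big)}{\sqrt{2\pi t}},$$
where $\mathbf\Gamma$ is the gamma function. By the Legendre transform formula for graphs with no separating edge, $\sum_n\epsilon_nt^n$ is the value of $\Omega$ at the unique solution $y\in t\mathbb Q[[t]]$ of $\partial\Omega/\partial y=0$.

Stirling's expansion has the form
$$\log\mathbf\Gamma(z+\tfrac12)\sim z\log z-z+\tfrac12\log2\pi+\sum_{m\ge1}c_mz^{1-2m}.$$
Putting $w=1+y-t/2$ and $z=w/t$ gives
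$$\Omega=1-w+w\log w+\sum_{m\ge1}c_mt^{2m}w^{1-2m}.$$
As a series in $w-1$ and $t$, this is even in $t$. Its critical value is therefore even in $t$, so $\epsilon_n=0$ for odd $n$. ∎
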